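\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newtheorem*{Fact}{Fact}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{Question}{Question}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\CP}{{\mathbb{CP}}}

\newcommand{\area}{\mathrm{Area}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\nul}{\mathrm{Nul}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A diamagnetic inequality for all eigenvalues of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, on any compact Riemannian manifold, a magnetic field lowers no
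eigenvalue of the Laplacian by more than a factor of $16$. The result extends to
Schr\"odinger operators, noncompact manifolds and connections of any rank.
A companion inequality with the sharp constant $4$ contains the Yang-Yau
inequality, and bounds all eigenvalues in a K\"ahler class on a projective
manifold with the growth rate of Weyl's law.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a connected Riemannian manifold, and let $E\to M$ be a Hermitian vector
bundle of rank $r$ with a unitary connection $\nabla$.
When $M$ is compact, we write
$$
\lambda_0(M)\leq \lambda_1(M)\leq\cdots,\qquad
\lambda_0(\nabla)\leq \lambda_1(\nabla)\leq\cdots
$$
for the eigenvalues of the Laplacian $-\Delta$ and of $\nabla^*\nabla$, repeated
according to multiplicity. If there is a boundary, both operators carry the Neumann
condition or both carry the Dirichlet condition.
For $r=1$, the operator $\nabla^*\nabla$ is a magnetic Laplacian.
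Our starting point is a pair of classical results.

\begin{Fact}
{\rm (i)\, (Kato \cite{Kato}, Hess-Schrader-Uhlenbrock \cite{HSU})}\,\,
Every section $s$ satisfies $|d|s||\leq |\nabla s|$. On a closed manifold,
$$
\sum_k e^{-t\lambda_k(\nabla)}\leq r\sum_k e^{-t\lambda_k(M)},\quad t>0.
$$
{\rm (ii)\, (Hersch \cite{Hersch}, Yang-Yau \cite{YangYau})}\,\,
Suppose that a closed Riemann surface $M$ carries a line bundle $L$ of degree $d$
with two independent holomorphic sections. Then
$\lambda_1(M)\cdot\area(M)\leq 8\pi d$ for every conformal metric.
\end{Fact}

The second statement is also a comparison of the two spectra.
For the Chern connection of constant curvature on $L$, the holomorphic sections are
the ground states of $\nabla^*\nabla$, with eigenvalue $2\pi d/\area(M)$.
Thus (ii) says that
\begin{equation}\label{yy}
\lambda_1(M)\leq 4\,\lambda_1(\nabla).
\end{equation}
Equality holds for $\mathcal{O}(1)$ over the round sphere.
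The theorem of Nayatani-Shoda \cite{NS}, which determines the supremum of
$\lambda_1\cdot\area$ in genus two, says that equality also holds for the canonical
bundle of the Bolza surface with a certain singular metric.

The diamagnetic inequality (i) compares ground states and heat traces, but not
individual higher eigenvalues, and \eqref{yy} shows that these can decrease.
Rozenblum \cite{Rozenblum} and Frank \cite{Frank} deduced from semigroup domination
that eigenvalue bounds of power type pass from $-\Delta$ to $\nabla^*\nabla$, with
a loss in the constant. Some loss is unavoidable \cite{FLW}.
The Cheeger inequalities of Lange-Liu-Peyerimhoff-Post \cite{LLPP} do concern a
single eigenvalue $\lambda_k(\nabla)$, but their constants grow with $k$.
This leads to the following question, to which we have found no answer in the
literature.

\begin{Question}
Is there an absolute constant $c$ such that $\lambda_k(M)\leq c\,\lambda_k(\nabla)$
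for every compact manifold, every magnetic field and every $k$?
\end{Question}

We show that there is. For a potential $V$, let $\ind(\nabla,V)$ and $\ind(V)$ be the
numbers of negative eigenvalues of $\nabla^*\nabla-V$ and $-\Delta-V$.
The definition for general $M$ is given in \S 1.

\begin{Main}
{\rm (i)}\,\, Let $M$ be any Riemannian manifold, and let $V\in L^1_{\rm loc}(M)$ be
real. For every integer $N\geq r$,
\begin{equation}\label{main-ineq}
\ind(\nabla,V)\leq N\cdot\ind(c\,V),\qquad c=4\left(\frac{N+1}{N+1-r}\right)^2.
\end{equation}
In particular, $\ind(\nabla,V)\leq (2r-1)\,\ind(16V)$.
If $M$ is compact, then $\lambda_k(M)\leq 16\,\lambda_{(2r-1)k}(\nabla)$, so that
every magnetic Laplacian satisfies
$$
\lambda_k(M)\leq 16\,\lambda_k(\nabla),\quad k=0,1,2,\ldots.
$$
{\rm (ii)}\,\, Let $M$ be closed, $r=1$ and $V$ smooth. If the kernel of
$\nabla^*\nabla-V$ has dimension $m$, then $-\Delta-4V$ has at least $m$ nonpositive
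eigenvalues. In particular, an eigenvalue $\lambda$ of $\nabla^*\nabla$ of
multiplicity $m$ satisfies $\lambda_{m-1}(M)\leq 4\lambda$.
\end{Main}

The constants do not depend on the dimension, the topology or the curvature of $M$
or $E$, and $V$ may change sign.
By (i), \emph{every} upper bound for the number of negative eigenvalues of a
Schr\"odinger operator holds, with $16V$ in place of $V$, in every magnetic field.
This includes bounds which are not of power type, such as the planar bounds of
Grigor'yan-Nadirashvili \cite{GN}.

Read in the other direction, the Main Theorem turns sections of a bundle into upper
bounds for $\lambda_k(M)$.
Bourguignon-Li-Yau \cite{BLY} extended the Yang-Yau inequality for $\lambda_1$ to
K\"ahler metrics on projective manifolds, and Kokarev \cite{Kokarev} bounded
$\lambda_k$ in a K\"ahler class by a constant times $k$.
In complex dimension $n$, we obtain a constant times $k^{1/n}$, which is the order
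in Weyl's law (Theorem \ref{kahler}). This is the analogue for K\"ahler classes of
Korevaar's theorem \cite{Korevaar} on conformal classes.
We also bound $\lambda_k(M)$ in terms of scalar curvature and maps to the sphere
(Corollary \ref{spin}).

The constant $4$ in (ii) is sharp for every $m\geq 2$.
We do not know the best constant in the Question, only that it lies between $4$ and
$16$. Our results do not determine the supremum of $\lambda_1\cdot\area$ in any new
genus. For recent work in genus three, see \cite{Ros}.

In \S 1, we define the index of a connection, relate it to the index of a meromorphic
function, and give examples which restrict the constants.
In \S 2, we derive the Main Theorem and its consequences from two lemmas on
quaternionic bundles, which are proved in \S 3 and \S 4.
Two appendices contain an algebraic identity and the construction of a frame of
finite energy.

\section{Index and nullity of a connection}

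We allow $M$ to be noncompact and to have a smooth boundary.
Compactly supported sections need not vanish on $\partial M$, and the Dirichlet
problem is obtained by deleting the boundary. Set
$$
Q_{\nabla,V}(s)=\int_M (|\nabla s|^2-V|s|^2),\qquad
Q_V(f)=\int_M (|df|^2-Vf^2).
$$
We define $\ind(\nabla,V)$ as the supremum of the dimensions of the complex subspaces
of $C_0^\infty(M,E)$ on which $Q_{\nabla,V}$ is negative definite.
We define $\ind(V)$ in the same way, using $Q_V$ and real subspaces of
$C_0^\infty(M,\R)$. Either number may be infinite.
On a closed manifold, $\nul(\nabla,V)$ is the dimension of the kernel of
$\nabla^*\nabla-V$.

Holomorphic line bundles have large nullity, by the following standard fact.

\begin{Proposition}\label{hermite}
Let $(M,\omega)$ be a closed K\"ahler manifold of complex dimension $n$, and let $L$
be a holomorphic line bundle. Set
$$
\beta(L)=2\pi n\,\frac{c_1(L)\cdot[\omega]^{n-1}}{[\omega]^n}.
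$$
Then $L$ has a Hermitian metric whose Chern connection satisfies
$\nabla^*\nabla=2\overline{\partial}^*\overline{\partial}+\beta(L)$.
In particular, $\nul(\nabla,\beta(L))=\dim H^0(M,L)$.
\end{Proposition}

\begin{proof}
For any Hermitian metric with curvature $R$, the Weitzenb\"ock formula reads
$\nabla^*\nabla=2\overline{\partial}^*\overline{\partial}+i\Lambda_\omega R$, and the
function $i\Lambda_\omega R$ has mean value $\beta(L)$.
Multiplying the metric by $e^{-\varphi}$ changes this function by a fixed nonzero
multiple of $\Delta\varphi$. We make it constant by solving a Poisson equation.
\end{proof}

Now let $g\colon M\to S^2$ be a nonconstant meromorphic function on a closed Riemann
surface with a smooth conformal metric.
The index of $g$ in the sense of \cite{MontielRos, NS} counts the eigenvalues below
$2$ of the pull-back of the round metric, and in our notation it is $\ind(|dg|^2)$.
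With the pull-back connection, the holomorphic sections of $g^*\mathcal{O}(1)$ form
the kernel of $\nabla^*\nabla-\frac14|dg|^2$.
For the hyperelliptic map of the Bolza surface, this kernel has dimension two, while
$\ind(|dg|^2)=1$ by \cite{NS}.
So the factor $4$ in part (ii) of the Main Theorem cannot be lowered on this surface.

Two more examples show what can be expected of the constants.
\begin{itemize}
\item Take $L=\mathcal{O}(k)$, $k\geq 1$, over $S^2$ with any metric. Then
$\lambda_0(\nabla)=\cdots=\lambda_k(\nabla)=2\pi k/\area$.
Metrics close to $k$ touching round spheres of equal size have
$\lambda_k(M)\cdot\area$ close to $8\pi k$ (see \cite{KNPP}).
Hence no constant below $4$ works, for any $k\geq 1$.
\item Take $L=\mathcal{O}(1)$ over $\CP^n$ with the Fubini-Study form in $c_1(L)$.
The eigenvalue $\beta(L)=2\pi n$ has multiplicity $n+1$, while
$\lambda_1(M)=4\pi(n+1)>2\beta(L)$.
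Hence no inequality $\ind(\nabla,V)\leq C\cdot\ind(2V)$ holds with an absolute
constant $C$, even for $r=1$.
\end{itemize}

\section{Proof of the Main Theorem}

The proof rests on Lemmas \ref{lemma-frame} and \ref{lemma-hopf} below, which we take
for granted in this section.
Each of them maps the sections of a quaternionic bundle linearly to vector-valued
functions, with control of the energy.

Let $\HH\supset\C$ be the quaternions, and set
$$
F=E\otimes_\C\HH=E\oplus Ej.
$$
In a local unitary frame of $E$, a section of $F$ is a column vector in $\HH^r$.
The transition matrices and the connection matrix are complex and act on the left,
while quaternionic scalars act on the right.
For $\sigma=s+tj$, we have $|\sigma|^2=|s|^2+|t|^2$ and
$|\nabla\sigma|^2=|\nabla s|^2+|\nabla t|^2$.
A complex space $H$ of sections of $E$ of dimension $m$ gives a right $\HH$-module
$H_\HH=H\oplus Hj$ of sections of $F$, of real dimension $4m$.

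For an $\R^p$-valued function, $Q_V$ will mean the sum over the components.
Suppose that $Q_V$ is negative definite on a real space $X$ of finite dimension,
consisting of bounded, compactly supported $\R^p$-valued functions of class $W^{1,2}$.
Then
\begin{equation}\label{counting}
\dim X\leq p\cdot\ind(V).
\end{equation}
To see this, let $Y$ be the span of all the components.
Since $X\subset Y^p$, the dimension of $X$ is at most $p$ times the index of $Q_V$
on $Y$. Mollification approximates a basis of $Y$ by smooth functions, in $W^{1,2}$
and boundedly almost everywhere, with supports in a fixed compact set.
The matrix of $Q_V$ converges under this approximation, so the index on $Y$ is at
most $\ind(V)$.

\begin{Lemma}\label{lemma-frame}
Let $U\subset M$ be open and relatively compact, and let $N\geq r$.
There is a measurable family of $\HH$-linear isometric embeddings
$q_x\colon F_x\to\HH^N$, $x\in U$, such that for every $\sigma\in C_0^\infty(U,F)$
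the function $q\sigma$ is of class $W^{1,2}$ and
\begin{equation}\label{form-ineq}
\int_U|d(q\sigma)|^2\leq 4\left(\frac{N+1}{N+1-r}\right)^2\int_U|\nabla\sigma|^2.
\end{equation}
\end{Lemma}

For $N=r=1$, the lemma says that a single quaternionic change of gauge makes the
ordinary Dirichlet integral at most $16$ times the magnetic one, for all sections at
once.

We prove part (i). Let $H\subset C_0^\infty(M,E)$ be a space of finite dimension $m$
on which $Q_{\nabla,V}$ is negative definite.
Choose $U$ containing the supports of its elements, and take $q$ from Lemma
\ref{lemma-frame}. Since $|q\sigma|=|\sigma|$ almost everywhere, every nonzero
$\sigma=s+tj\in H_\HH$ satisfies
$$
Q_{cV}(q\sigma)\leq c\,\bigl(Q_{\nabla,V}(s)+Q_{\nabla,V}(t)\bigr)<0.
$$
Thus $qH_\HH$ is a negative space of $\R^{4N}$-valued functions of real dimension
$4m$. By \eqref{counting}, $4m\leq 4N\cdot\ind(cV)$, which is \eqref{main-ineq}.
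The choice $N=2r-1$ gives $c=16$.

If $M$ is compact, let $V$ be any constant larger than $\lambda_{(2r-1)k}(\nabla)$.
Then $\ind(\nabla,V)>(2r-1)k$, so $\ind(16V)\geq k+1$, that is, $\lambda_k(M)<16V$.
This completes the proof of (i).

For part (ii), let $r=1$. For sections $\tau,\sigma$ of $F$, set
$$
b(\tau,\sigma)=\overline{\tau}\,i\,\sigma,\qquad \mu(\tau)=b(\tau,\tau).
$$
The transition functions are unit complex numbers and commute with $i$, so these are
globally defined $\HH$-valued functions.
The function $\mu(\tau)$ is purely imaginary, and $|\mu(\tau)|=|\tau|^2$.
Its direction is the Hopf map of $\tau$, which for a pair of holomorphic sections on
a Riemann surface is the test map of Hersch and Yang-Yau.

\begin{Lemma}\label{lemma-hopf}
Let $M$ be closed, $r=1$ and $W\in C^\infty(M)$.
Let $H\neq\{0\}$ be a finite-dimensional space of smooth sections of $E$ such that
$Q_W(\mu(\tau))<0$ for every nonzero $\tau\in H_\HH$.
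Then there is $\tau\in H_\HH$ such that
$$
Q_W(b(\tau,\sigma))<0,\quad \forall\sigma\in H_\HH\setminus\{0\}.
$$
\end{Lemma}

Let $H$ be the kernel of $\nabla^*\nabla-V$, and let $\tau\in H_\HH$.
Pairing the equation $\nabla^*\nabla\tau=V\tau$ with $|\tau|^2\tau$ and integrating,
we get
$$
\int_M\Bigl(|\tau|^2|\nabla\tau|^2+\frac12\bigl|d|\tau|^2\bigr|^2\Bigr)
=\int_M V|\tau|^4.
$$
Moreover, $d\mu(\tau)=b(\nabla\tau,\tau)+b(\tau,\nabla\tau)$, so that
$|d\mu(\tau)|\leq 2|\tau||\nabla\tau|$. Therefore
$$
\int_M|d\mu(\tau)|^2\leq 4\int_M V|\mu(\tau)|^2,
$$
and Lemma \ref{lemma-hopf} applies with $W=4V+\varepsilon$ for every $\varepsilon>0$.
The resulting map $\sigma\mapsto b(\tau,\sigma)$ is real linear, and it is injective
because $Q_W(0)=0$.
Its image is a negative space of $\R^4$-valued functions of dimension $4m$.
By \eqref{counting}, $\ind(4V+\varepsilon)\geq m$.
Letting $\varepsilon\to0$ proves (ii), and with it the Main Theorem.

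We turn to the geometric consequences.

\begin{Theorem}\label{kahler}
Let $(M,\omega)$ be a closed K\"ahler manifold of complex dimension $n$, and let
$k\geq1$. If $L$ is a holomorphic line bundle with $\dim H^0(M,L)\geq k+1$, then
\begin{equation}\label{kahler-ineq}
\lambda_k(M)\leq 8\pi n\,\frac{c_1(L)\cdot[\omega]^{n-1}}{[\omega]^n}.
\end{equation}
If $L_0$ is very ample, then for every $k\geq1$,
\begin{equation}\label{weyl-ineq}
\lambda_k(M)\leq 8\pi n\,\frac{c_1(L_0)\cdot[\omega]^{n-1}}{[\omega]^n}\,
\bigl\lceil (n!\,k)^{1/n}\bigr\rceil.
\end{equation}
\end{Theorem}

\begin{proof}
The first inequality is part (ii) of the Main Theorem, applied to the connection of
Proposition \ref{hermite}.
For the second, a generic linear projection gives a surjective holomorphic map
$M\to\CP^n$ which pulls $\mathcal{O}(1)$ back to $L_0$. Hence
$$
\dim H^0(M,L_0^{\otimes\ell})\geq\binom{n+\ell}{n}>\frac{\ell^n}{n!},
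$$
and we apply \eqref{kahler-ineq} to $L_0^{\otimes\ell}$ with
$\ell=\lceil (n!\,k)^{1/n}\rceil$.
\end{proof}

The right-hand sides depend only on the K\"ahler class, which need not be rational.
The exponent $1/n$ is optimal by Weyl's law.
For $n=k=1$, \eqref{kahler-ineq} is the Yang-Yau inequality.
For $M=\CP^1$, it recovers the sharp bound $\lambda_k\cdot\area\leq8\pi k$ of
Karpukhin-Nadirashvili-Penskoi-Polterovich \cite{KNPP}.
The constant in \eqref{kahler-ineq} is optimal for every $n$ and $k$, as one sees by
taking the product of a nearly extremal $\CP^1$ with a sufficiently small K\"ahler
manifold. For particular $M$ and $k=1$, the bound of \cite{BLY} can be smaller.
We have not proved an analogue of \eqref{weyl-ineq} for nonprojective manifolds.

Part (i) applies to any operator with a Weitzenb\"ock formula.
We give one instance, in which a smooth map to the unit sphere takes the place of a
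meromorphic function. Let $\|\Lambda^2df\|$ denote the pointwise operator norm of
$df$ on two-vectors.

\begin{Corollary}\label{spin}
Let $M$ be a closed spin manifold of even real dimension $n$, and let $k\geq1$.
If $f\colon M\to S^n$ is smooth and $|\deg f|\geq 2^nk$, then
$$
\lambda_k(M)\leq 4\max_M\bigl(n(n-1)\|\Lambda^2df\|-\mathrm{Scal}\bigr).
$$
\end{Corollary}

\begin{proof}
Let $E$ be the tensor product of the spinor bundle of $M$ with the pull-back of the
spinor bundle of $S^n$. It has rank $r=2^n$.
We use two facts from Llarull's work \cite{Llarull} on the Dirac operator $D$ of $E$.
By the index theorem, $\dim\ker D\geq2|\deg f|$. By the Lichnerowicz formula,
$$
D^2\geq\nabla^*\nabla+\frac14\bigl(\mathrm{Scal}-n(n-1)\|\Lambda^2df\|\bigr).
$$
Since $2|\deg f|\geq(2r-1)k+1$, it follows that $\lambda_{(2r-1)k}(\nabla)$ is at most
one quarter of the maximum in the statement. Now apply part (i).
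\end{proof}

\section{Proof of Lemma \ref{lemma-frame}}

We choose $q$ by minimizing its energy and then average the second variation.
Energy-minimizing frames are familiar from Uhlenbeck \cite{Uhlenbeck} and H\'elein
\cite{Helein}. Averaged second variations are used for harmonic maps to spheres by
Schoen-Uhlenbeck \cite{SchoenUhlenbeck} and Karpukhin-Stern \cite{KarpukhinStern},
and for homogeneous targets, including $Sp(N)$, by Howard-Wei \cite{HowardWei} and
Ohnita \cite{Ohnita}.
In our argument the variations are built from the section $\sigma$ to be estimated.

For quaternionic vectors and matrices of the same size, write
$\langle S,T\rangle=\re\tr(S^*T)$. Recall that $\re\tr(ST)=\re\tr(TS)$.
In a local unitary frame with $\nabla=d+A$, a homomorphism $q\colon F\to\HH^N$ is an
$N\times r$ matrix. Its covariant derivative is $\nabla q=dq-qA$, so that
$d(q\sigma)=(\nabla q)\sigma+q\nabla\sigma$.

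Let $\mathcal{A}$ be the set of homomorphisms over $U$ of class $W^{1,2}_{\rm loc}$
such that $q^*q=1$ almost everywhere and
$$
\mathcal{E}(q):=\int_U|\nabla q|^2<\infty.
$$
Although $F$ may be topologically nontrivial, $\mathcal{A}$ is not empty. We show this
in Appendix B.
By Rellich's theorem, a minimizing sequence has a subsequence which converges almost
everywhere, with covariant derivatives converging weakly in $L^2$.
The limit $q$ belongs to $\mathcal{A}$ and minimizes $\mathcal{E}$.
We shall need no further regularity of $q$.

Let $\xi$ be a bounded, compactly supported $W^{1,2}$ function with values in the
skew-Hermitian quaternionic $N\times N$ matrices, and put $h=e^{t\xi}$.
Then $hq\in\mathcal{A}$ and $|\nabla(hq)|=|\nabla q+h^{-1}dh\cdot q|$, where
$$
h^{-1}dh=\int_0^te^{-s\xi}\,d\xi\,e^{s\xi}\,ds
=t\,d\xi-\frac{t^2}{2}[\xi,d\xi]+O(|t|^3|d\xi|).
$$
Since $\mathcal{E}(hq)$ is least at $t=0$, its coefficient of $t^2$ is nonnegative:
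\begin{equation}\label{stability}
\int_U\Bigl(|d\xi\cdot q|^2-\langle\nabla q,[\xi,d\xi]\,q\rangle\Bigr)\geq0.
\end{equation}

For $v,\psi\in\HH^N$, define the skew-Hermitian matrix
$$
\xi_v(\psi)=\psi v^*-v\psi^*.
$$
Let $v$ run through the $4N$ vectors having one entry in $\{1,i,j,k\}$ and all other
entries zero. In Appendix A we verify that
\begin{equation}\label{casimir}
\sum_v\xi_v(\psi)\,\xi_v(\phi)=-4(N+1)\,\psi\phi^*-4\langle\psi,\phi\rangle I,
\quad \psi,\phi\in\HH^N.
\end{equation}

Fix $\sigma\in C_0^\infty(U,F)$ and set $\psi=q\sigma$. This function is bounded,
compactly supported and of class $W^{1,2}$, so we may take $\xi=\xi_v(\psi)$ in
\eqref{stability}. We compute the sum over $v$ of the integrands.
Let a prime denote the covariant derivative along a unit tangent vector, and put
$y=q^*\psi'$. We have
$$
q^*\psi=\sigma,\qquad q'\sigma=\psi'-q\sigma',\qquad q^*q'\sigma=y-\sigma',
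$$
and $q^*q'$ is skew-Hermitian because $q^*q=1$.

By \eqref{casimir} and $\tr(q^*q)=r$,
\begin{equation}\label{first-term}
\sum_v|\xi_v(\psi')\,q|^2
=-\re\tr\Bigl(q^*\sum_v\xi_v(\psi')^2\,q\Bigr)
=4(N+1)|y|^2+4r|\psi'|^2.
\end{equation}
Again by \eqref{casimir},
$$
\sum_v[\xi_v(\psi),\xi_v(\psi')]\,q=-4(N+1)(\psi y^*-\psi'\sigma^*).
$$
The inner products of the two terms with $q'$ are
\begin{align*}
\langle q',\psi y^*\rangle
&=\langle q'y,q\sigma\rangle=-\langle y,q^*q'\sigma\rangle
=\langle y,\sigma'\rangle-|y|^2,\\
\langle q',\psi'\sigma^*\rangle
&=\langle q'\sigma,\psi'\rangle=|\psi'|^2-\langle y,\sigma'\rangle.
\end{align*}
Hence
\begin{equation}\label{second-term}
-\sum_v\langle q',[\xi_v(\psi),\xi_v(\psi')]\,q\rangle
=4(N+1)\bigl(2\langle y,\sigma'\rangle-|y|^2-|\psi'|^2\bigr).
\end{equation}

The terms in $|y|^2$ cancel when we add \eqref{first-term} and \eqref{second-term}.
Note that $\langle y,\sigma'\rangle=\langle\psi',q\sigma'\rangle$.
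Summing over an orthonormal basis of tangent vectors and using \eqref{stability}, we
arrive at
$$
(N+1-r)\int_U|d\psi|^2\leq 2(N+1)\int_U\langle d\psi,q\nabla\sigma\rangle.
$$
Since $|q\nabla\sigma|=|\nabla\sigma|$, the Cauchy-Schwarz inequality gives
\eqref{form-ineq}.

\section{Proof of Lemma \ref{lemma-hopf}}

Here we average a second variation in the finite-dimensional space $H_\HH$.
Give this space the real $L^2$ inner product $(\cdot,\cdot)$ with norm $\|\cdot\|$,
and let $Q_W(\cdot,\cdot)$ be the symmetric bilinear form of $Q_W$.

The function $Q_W(\mu(\cdot))$ is a homogeneous quartic polynomial on $H_\HH$.
Let $\tau$ be a point of the unit sphere where it is largest, and call its value there
$-\kappa$. By hypothesis $\kappa>0$. For all $\sigma\in H_\HH$ and $t\in\R$,
\begin{equation}\label{quartic}
Q_W(\mu(\tau+t\sigma))+\kappa\|\tau+t\sigma\|^4\leq0,
\end{equation}
with equality at $t=0$. Since $b(\sigma,\tau)=-\overline{b(\tau,\sigma)}$, we have
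$$
\mu(\tau+t\sigma)=\mu(\tau)+2t\im b(\tau,\sigma)+t^2\mu(\sigma).
$$
The coefficient of $t^2$ in \eqref{quartic} is nonpositive, that is,
$$
4Q_W(\im b(\tau,\sigma))+2Q_W(\mu(\tau),\mu(\sigma))
+\kappa\bigl(2\|\sigma\|^2+4(\tau,\sigma)^2\bigr)\leq0.
$$

We replace $\sigma$ by $\sigma e$ and sum over $e\in\{1,i,j,k\}$.
The second term disappears, because
$$
\sum_e\mu(\sigma e)=\sum_e\overline{e}\,\mu(\sigma)\,e=4\re\mu(\sigma)=0.
$$
In the first term, $b(\tau,\sigma e)=b(\tau,\sigma)e$.
Each real component of $b(\tau,\sigma)$ occurs, up to sign, exactly three times among
the components of the four functions $\im(b(\tau,\sigma)e)$. Therefore
$$
12\,Q_W(b(\tau,\sigma))+8\kappa\|\sigma\|^2\leq0,
$$
and the lemma follows.

\section*{Appendix A}

We verify the identity \eqref{casimir}.
For $x\in\HH$, with $e$ running through $\{1,i,j,k\}$, we have
$$
\sum_e e\,x\,\overline{e}=4\re x,\qquad
\sum_e e\,x\,e=\sum_e\overline{e}\,x\,\overline{e}=-2\overline{x},
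$$
as one checks for $x=1,i,j,k$. Applying these formulae entry by entry gives
\begin{align*}
&\sum_v v^*v=4N, &&\sum_v v\,x\,v^*=4(\re x)I,\\
&\sum_v v^*\phi\,v^*=-2\phi^*, &&\sum_v v\,\psi^*v=-2\psi.
\end{align*}
Now expand
$$
\xi_v(\psi)\,\xi_v(\phi)=\psi\,(v^*\phi\,v^*)-\psi\,(v^*v)\,\phi^*
-v\,(\psi^*\phi)\,v^*+(v\,\psi^*v)\,\phi^*.
$$
The sums over $v$ of the four terms are $-2\psi\phi^*$, $-4N\psi\phi^*$,
$-4\langle\psi,\phi\rangle I$ and $-2\psi\phi^*$. Their total is \eqref{casimir}.

\section*{Appendix B}

We prove that the set $\mathcal{A}$ of \S 3 is not empty.
Since $\HH^r\subset\HH^N$, it is enough to treat $N=r$.
The argument is a form of the generic projection method of Hardt-Lin \cite{HardtLin}.
It works because the singular quaternionic matrices have real codimension four.

Using finitely many local unitary frames and functions $\chi_a$ with
$\sum\chi_a^2=1$, we obtain a smooth isometric embedding $\iota\colon F\to\HH^p$ over a
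neighborhood of the compact set $\overline{U}$, for some $p$.
Let $G$ be a random $r\times p$ quaternionic matrix whose real components are
independent standard Gaussian variables, and set $T=G\iota$.
At each point, $T$ is a standard Gaussian $r\times r$ matrix in any unitary frame.
Moreover, $|\nabla T|\leq C|G|$ on $U$.

Let $\|\cdot\|$ now denote the operator norm, with $\|T^{-1}\|=\infty$ if $T$ is
singular. The length of the $a$-th row of $T^{-1}$ is the reciprocal of the distance
from the $a$-th column of $T$ to the quaternionic span of the other columns.
This distance is distributed as the length of a standard Gaussian vector in $\R^4$,
whose reciprocal has a finite third moment.
So $\mathbb{E}\|T^{-1}\|^3$ is a finite constant, and H\"older's inequality gives
$$
\mathbb{E}\int_U\|T^{-1}\|^2|\nabla T|^2
\leq C^2\int_U\bigl(\mathbb{E}\|T^{-1}\|^3\bigr)^{2/3}
\bigl(\mathbb{E}|G|^6\bigr)^{1/3}<\infty.
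$$
We may therefore fix $G$ so that $T$ is invertible almost everywhere and
$\|T^{-1}\|\,|\nabla T|\in L^2(U)$.

For $\varepsilon>0$, consider the smooth homomorphism
$$
q_\varepsilon=T(T^*T+\varepsilon)^{-1/2}=\frac2\pi\int_0^\infty TR_s\,ds,
\qquad R_s=(T^*T+\varepsilon+s^2)^{-1}.
$$
Along any tangent vector,
$$
(TR_s)'=T'R_s-TR_s\,T'^*\,TR_s-TR_sT^*\,T'R_s.
$$
We have $\|TR_s\|^2\leq\|R_s\|$ and $\|TR_sT^*\|\leq1$, so each of the three terms has
norm at most $\|T'\|\,\|R_s\|$.
Since $\|R_s\|\leq(\|T^{-1}\|^{-2}+s^2)^{-1}$, integration in $s$ yields
$$
\|q_\varepsilon'\|\leq3\,\|T^{-1}\|\,\|T'\|.
$$
Thus $\nabla q_\varepsilon$ is bounded in $L^2(U)$, and $\|q_\varepsilon\|\leq1$.
As $\varepsilon\to0$, $q_\varepsilon$ converges almost everywhere to
$q=T(T^*T)^{-1/2}$. This limit has finite energy and satisfies $q^*q=1$, so it
belongs to $\mathcal{A}$.

\begin{thebibliography}{99}

\bibitem{BLY}
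J.-P. Bourguignon, P. Li and S.-T. Yau,
Upper bound for the first eigenvalue of algebraic submanifolds,
Comment. Math. Helv. \textbf{69} (1994), 199--207.

\bibitem{Frank}
R. L. Frank,
Remarks on eigenvalue estimates and semigroup domination,
arXiv:0903.0561.

\bibitem{FLW}
R. L. Frank, M. Loss and T. Weidl,
P\'olya's conjecture in the presence of a constant magnetic field,
J. Eur. Math. Soc. \textbf{11} (2009), 1365--1383.

\bibitem{GN}
A. Grigor'yan and N. Nadirashvili,
Negative eigenvalues of two-dimensional Schr\"odinger operators,
Arch. Ration. Mech. Anal. \textbf{217} (2015), 975--1028.

\bibitem{HardtLin}
R. Hardt and F.-H. Lin,
Mappings minimizing the $L^p$ norm of the gradient,
Comm. Pure Appl. Math. \textbf{40} (1987), 555--588.

\bibitem{Helein}
F. H\'elein,
Harmonic maps, conservation laws and moving frames,
2nd ed., Cambridge Univ. Press, 2002.

\bibitem{Hersch}
J. Hersch,
Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes,
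C. R. Acad. Sci. Paris \textbf{270} (1970), 1645--1648.

\bibitem{HSU}
H. Hess, R. Schrader and D. A. Uhlenbrock,
Kato's inequality and the spectral distribution of Laplacians on compact Riemannian
manifolds,
J. Differential Geom. \textbf{15} (1980), 27--37.

\bibitem{HowardWei}
R. Howard and S. W. Wei,
Nonexistence of stable harmonic maps to and from certain homogeneous spaces and
submanifolds of Euclidean space,
Trans. Amer. Math. Soc. \textbf{294} (1986), 319--331.

\bibitem{KNPP}
M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich,
An isoperimetric inequality for Laplace eigenvalues on the sphere,
J. Differential Geom. \textbf{118} (2021), 313--333.

\bibitem{KarpukhinStern}
M. Karpukhin and D. Stern,
Existence of harmonic maps and eigenvalue optimization in higher dimensions,
Invent. Math. \textbf{236} (2024), 713--778.

\bibitem{Kato}
T. Kato,
Schr\"odinger operators with singular potentials,
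Israel J. Math. \textbf{13} (1972), 135--148.

\bibitem{Kokarev}
G. Kokarev,
Bounds for Laplace eigenvalues of K\"ahler metrics,
Adv. Math. \textbf{365} (2020), 107061.

\bibitem{Korevaar}
N. Korevaar,
Upper bounds for eigenvalues of conformal metrics,
J. Differential Geom. \textbf{37} (1993), 73--93.

\bibitem{LLPP}
C. Lange, S. Liu, N. Peyerimhoff and O. Post,
Frustration index and Cheeger inequalities for discrete and continuous magnetic
Laplacians,
Calc. Var. Partial Differential Equations \textbf{54} (2015), 4165--4196.

\bibitem{Llarull}
M. Llarull,
Sharp estimates and the Dirac operator,
Math. Ann. \textbf{310} (1998), 55--71.

\bibitem{MontielRos}
S. Montiel and A. Ros,
Schr\"odinger operators associated to a holomorphic map,
Lecture Notes in Math. \textbf{1481}, Springer, 1991, 147--174.

\bibitem{NS}
S. Nayatani and T. Shoda,
Metrics on a closed surface of genus two which maximize the first eigenvalue of the
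Laplacian,
C. R. Math. Acad. Sci. Paris \textbf{357} (2019), 84--98.

\bibitem{Ohnita}
Y. Ohnita,
Stability of harmonic maps and standard minimal immersions,
Tohoku Math. J. \textbf{38} (1986), 259--267.

\bibitem{Ros}
A. Ros,
Minimal immersions by first eigenfunctions of Riemann surfaces with large conformal
automorphism groups. The Klein quartic,
arXiv:2610.25592.

\bibitem{Rozenblum}
G. Rozenblum,
Domination of semigroups and estimates for eigenvalues,
St. Petersburg Math. J. \textbf{12} (2001), 831--845.

\bibitem{SchoenUhlenbeck}
R. Schoen and K. Uhlenbeck,
Regularity of minimizing harmonic maps into the sphere,
Invent. Math. \textbf{78} (1984), 89--100.

\bibitem{Uhlenbeck}
K. Uhlenbeck,
Connections with $L^p$ bounds on curvature,
Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem{YangYau}
P. C. Yang and S.-T. Yau,
Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds,
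Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 55--63.

\end{thebibliography}

\end{document}
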